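# Binding energies and bond lengths of Coulomb molecules, uniformly in the nuclear charges

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the many-electron Schrödinger operator, we prove that the Born–Oppenheimer energy of any molecule, measured from its separated atoms, equals the Thomas–Fermi value up to an arbitrarily small relative error and a constant per atom. The constant does not depend on the number, charges or positions of the nuclei. This gives charge-independent bounds on binding energies and bond lengths, and proves Solovej's generalized ionization conjecture for molecules. We also bound the excess charge of a molecule by its diameter.

## 1. Introduction

Put $v(x)=1/|x|$, $I(f,g)=\iint f(x)v(x-y)g(y)$ and $D(f)=\frac12I(f,f)$. For a finite, compactly supported measure $\mathfrak m\ge0$, let $E_N(\mathfrak m)$ be the bottom of the spectrum of
$$H=\sum_{i=1}^N\big(-\Delta_i-v*\mathfrak m(x_i)\big)+\sum_{i<j}v(x_i-x_j)$$
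on $\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$, and put $E(\mathfrak m)=\inf_NE_N(\mathfrak m)$. The Thomas–Fermi (TF) energy is
$$E^{TF}(\mathfrak m)=\min_{\rho\ge0}\int j(\rho)-I(\rho,\mathfrak m)+D(\rho),\qquad j(\rho)=\tfrac35(3\pi^2)^{2/3}\rho^{5/3}.$$
For a molecule $\mathfrak m=\sum_{k=1}^MZ_k\delta_{R_k}$, let $U=\sum_{k<l}Z_kZ_l/|R_k-R_l|$ and
$$\mathcal D(\mathfrak m)=E(\mathfrak m)+U-\sum_kE(Z_k\delta_0).$$
Define $\mathcal D^{TF}$ in the same way. Teller's theorem says that $\mathcal D^{TF}\ge0$.

The ionization conjecture, in its broad form [S3], asserts that the quantities of chemistry stay of order one as $Z\to\infty$, although total energies are of order $Z^{7/3}$.

**Previous results.** For the number of electrons bound by an atom, Lieb [L2] proved $N<2Z+1$, Nam [N] proved $N<1.22Z+3Z^{1/3}$, and Hundertmark, Pattakos and Schulz [HPS] proved $N<1.1185Z+O(Z^{1/3})$. Recent preprints of OpenAI [O] prove $N\le\sum Z_k+CM$. They also prove uniform bounds, and Solovej's conjectured asymptotics, for the ionization energies and radii of atoms.

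These works do not treat the energy or length of a chemical bond. Stability of matter [LS] bounds the binding energy only by $C\sum Z_k^{7/3}$. After earlier work of Solovej [S1], the best results I know are Ivrii's [I], for fixed $M$ and comparable charges. They determine energies up to $O(Z^{5/3-\delta})$ and show that bond lengths are at least $Z^{-5/21+\delta}$, for a small $\delta>0$. Solovej [S3] conjectured a universal $R^{-7}$ law for diatomic Born–Oppenheimer curves. It was proved in reduced Hartree–Fock theory by Samojlow [Sa] and for local Kohn–Sham models by Goto [G].

**New results.** The constants $c,C>0$ in the theorems are universal.

**Theorem 1.** For every $\eta>0$ there is $C_\eta$ such that, for all $M$, all $Z_k>0$ and all distinct $R_k$,
$$|\mathcal D(\mathfrak m)-\mathcal D^{TF}(\mathfrak m)|\le\eta\,\mathcal D^{TF}(\mathfrak m)+C_\eta M .$$

**Theorem 2.** Let the $Z_k$ be positive integers, and let $E^{at}(Z)=E_Z(Z\delta_0)$ be the energy of the neutral atom.

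(a) *Binding energy.* For every $N$,
$$E_N(\mathfrak m)+U\ge\sum_kE^{at}(Z_k)+\tfrac12\mathcal D^{TF}(\mathfrak m)-CM.$$

(b) *Size of bound systems.* Suppose $E_N(\mathfrak m)+U\le\sum_kE^{at}(Z_k)$ for some $N$. For every $t\in(0,1]$ one can delete at most $CtM$ nuclei so that the others have mutual distances at least $t$. In particular, all bond lengths are at least $c/M$, and $\bigcup_kB(R_k,1)$ has volume at least $cM$.

(c) *Bond lengths of stable molecules.* Suppose that splitting off one atom never lowers the energy, that is, $\mathcal D(\mathfrak m)\le\mathcal D(\mathfrak m-Z_k\delta_{R_k})$ for all $k$. Then all bond lengths are at least $c$.

(d) *Solovej's conjecture.* Let $M=2$ and $R=|R_1-R_2|$. Let $D_\infty R^{-7}$ be the large-charge limit of $\mathcal D^{TF}$ [BL]. Then, as $R\to0$,
$$\limsup_{Z_1,Z_2\to\infty}\big|E_{Z_1+Z_2}(\mathfrak m)+U-E^{at}(Z_1)-E^{at}(Z_2)-D_\infty R^{-7}\big|=o(R^{-7}).$$

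**Theorem 3.** Let $\mathfrak m$ have total charge $Z\ge1$ and support in a ball of radius $R$. If $E_N(\mathfrak m)$ is an eigenvalue, then $N\le Z+C(1+R)$.

For a cluster of radius $O(M^{1/3})$, this improves the excess charge $CM$ of [O] to $CM^{1/3}$. It also covers eigenvalues at threshold. Our constants come from compactness arguments and are not explicit.

**Method.** Sections 3 and 4 compare the potential of every state with the TF potential, by a maximum principle taken jointly over points and states. We then remove the nuclei one at a time. A heavy core is first exchanged for a much lighter one, which is then switched off by the Feynman–Hellmann formula (Section 7). The main obstacle is the van der Waals attraction between fast fluctuations of different cores. We control it in Section 6, using a finer screening estimate from Section 5.

Several ideas have precedents. Measuring energy from $\inf_NE_N$, conditioning on noisy observations to obtain a local TF law, and using a local length defined by the nuclear charge all appear in [O]. The role of the Sommerfeld solution follows [S2]. Identity (2.1) is the Benguria–Lieb argument used in [L2, N, HPS]. We use Fock-space localization as in [Le]. No result of [O] is assumed.

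## 2. Preliminaries

Write $B_r=B(0,r)$, and let $[f]_r$ be the root mean square of $f$ over $B_{2r}\setminus B_r$. Fix a radial cutoff $\theta$, equal to $1$ on $B_1$ and $0$ outside $B_2$, with $\sqrt\theta$ and $\sqrt{1-\theta}$ smooth. Put $\theta_r=\theta(\cdot/r)$. Let $\varphi_a$ be a standard radial mollifier supported in $B_a$, and put $v_a=v*\varphi_a\le v$.

### States

A *state* $\Gamma$ is a number-conserving density matrix on fermionic Fock space, with bounded particle number and finite kinetic energy. It has a one-body matrix $\gamma$, a density $\rho=\rho_\Gamma$ and a density of ordered pairs $\rho^{(2)}$. Put
$$T(\gamma)=\operatorname{tr}(-\Delta\gamma),\qquad e(\Gamma)=\langle H\rangle_\Gamma-E(\mathfrak m)\ge0,\qquad\phi_\Gamma=v*(\mathfrak m-\rho).$$
We use the Lieb–Thirring inequality $T(\gamma)\ge c\int\rho^{5/3}$ for $0\le\gamma\le1$, the IMS formula and the HVZ theorem.

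Let $\Psi$ be an eigenfunction, and let $\Gamma_x$ be the state of the other electrons given one electron at $x$. Testing the equation with $\zeta(x_1)^2\Psi$, for real, bounded, Lipschitz $\zeta$, gives
$$T(\zeta\gamma\zeta)+\int\zeta^2\rho\,\big[e(\Gamma_x)-e(\Psi)-\phi_{\Gamma_x}(x)\big]dx=\int|\nabla\zeta|^2\rho.\tag{2.1}$$
If the eigenvalue is $E_N$, letting $\zeta^2\uparrow1+|x|$ gives $\binom N2\le C_{\mathfrak m}N$. By HVZ, $E(\mathfrak m)$ is therefore finite and attained. A *ground state* will mean an eigenfunction with $e=0$. The same argument applies if the electron repulsion is halved, or if a bounded, compactly supported negative charge density is added to $\mathfrak m$.

The concave function $t\mapsto E(\mathfrak m+t\nu)$ has derivative $-I(\rho_t,\nu)$ for almost every $t$, where $\rho_t$ is a ground-state density. This Feynman–Hellmann formula also holds in TF theory.

### Potential theory

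Let $B\Subset B'$ be balls. Suppose $\Delta g=f-\nu$ on $B'$, with a measure $\nu\ge0$. Subtracting the potential of $f$ makes $g$ superharmonic. The mean value and weak Harnack inequalities then give
$$\operatorname{avg}_{B(x,t)}g\le g(x)+Ct^{1/5}\|f\|_{5/3},\tag{2.2}$$
$$\|g\|_{L^{5/2}(B)}+\nu(B)\le C\big(\inf_Bg+\|f\|_{5/3}\big)\quad\text{if }g\ge0.\tag{2.3}$$
Suppose a family is bounded in $L^1_{loc}$ and its Laplacians are bounded on one side by measures of bounded mass. Then the Laplacians have locally bounded mass, and the family is precompact in $L^{5/2}_{loc}$.

For $0\le V\in L^2(B')$, the Green functions of $-\Delta+V$ and $-\Delta$ on $B'$ are comparable [CFZ]. Hence, for $0\le g\in L^2(B')$,
$$-\Delta g+Vg\ge\nu\ge0\quad\Longrightarrow\quad g\ge c\,\nu(B)\ \text{ a.e. on }B,\tag{2.4}$$
where $c$ depends only on the balls and on a bound for $\|V\|_2$.

If $u=v*\mu$ and $f$ is smooth with $\nabla f$ compactly supported, then
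$$v*(f\mu)=fu+\tfrac1{4\pi}v*\big(2\nabla\cdot(u\nabla f)-u\Delta f\big).\tag{2.5}$$

### Thomas–Fermi theory

We use the following facts [L1, BL]. The potential $\Phi=\Phi_{\mathfrak m}=v*(\mathfrak m-\rho^{TF})$ satisfies $\rho^{TF}=k_0\Phi^{3/2}$ with $k_0=1/(3\pi^2)$, and
$$0\le\Phi_{\mathfrak m}\le\Phi_{\mathfrak m+\mathfrak m'}\le\Phi_{\mathfrak m}+\Phi_{\mathfrak m'},\qquad\Phi_{\mathfrak m}(x)\le C\operatorname{dist}(x,\operatorname{supp}\mathfrak m)^{-4}.\tag{2.6}$$
The Sommerfeld solution is $S(x)=81\pi^2|x|^{-4}$, and $\Phi_{Z\delta_0}/S\to1$ as $Z|x|^3\to\infty$.

To work *at scale $L$* means to measure lengths, charges, potentials and energies in the units $L$, $L^{-3}$, $L^{-4}$ and $L^{-7}$. TF theory is invariant under this change. The kinetic operator becomes $-L^2\Delta$, the empirical measure becomes $\hat\rho=L^3\sum\delta_{x_i}$, and IMS errors carry a factor $L^2$.

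For $\mathfrak m\ne0$ define the $1$-Lipschitz function
$$\ell(x)=\inf\{r:\ r^3\mathfrak m(\bar B(x,r))\ge1\}.$$
With $\ell=\ell(x)$ we have $\mathfrak m(B(x,\ell))\le\ell^{-3}\le\mathfrak m(\bar B(x,\ell))$, and
$$c\ell^{-4}\le\Phi\le v*(\mathfrak m1_{B(x,\ell)})+C\ell^{-4}\quad\text{on }B(x,\ell/2).\tag{2.7}$$
The upper bound follows from (2.6). For the lower bound, decrease $\mathfrak m$ to a measure of mass $\ell^{-3}$ in $\bar B(x,\ell)$ and apply (2.4) at scale $\ell$.

## 3. A local variational inequality

Define the correlation energy
$$\mathcal C_\Gamma(w,f)=\iint w(x)f(y)\,\frac{\rho^{(2)}(x,y)-\rho(x)\rho(y)}{|x-y|}.$$
Then $\langle H\rangle_\Gamma=\mathcal E(\gamma)+\frac12\mathcal C_\Gamma(1,1)$, where $\mathcal E(\gamma)=T(\gamma)-I(\rho,\mathfrak m)+D(\rho)$.

**Gluing.** Let $\chi^2+\zeta^2=1$. Restrict the product state $\Gamma\otimes\Gamma'$, on the Fock space over $L^2\oplus L^2$, to the operators $a(\chi f\oplus\zeta f)$. These satisfy the canonical anticommutation relations. The resulting state $\tilde\Gamma$ has
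$$\tilde\gamma=\chi\gamma\chi+\zeta\gamma'\zeta,\qquad\mathcal C_{\tilde\Gamma}(1,1)\le\mathcal C_\Gamma(\chi^2,\chi^2)+\mathcal C_{\Gamma'}(\zeta^2,\zeta^2).\tag{3.1}$$
Indeed, the only further term in the expansion of the pair density is $-2(\chi\zeta)(x)(\chi\zeta)(y)\operatorname{Re}\gamma(x,y)\gamma'(y,x)$. Its Coulomb energy is nonpositive, because a product of positive definite kernels is positive definite.

We may take $\Gamma'$ quasi-free, with any trace-class $0\le\gamma'\le1$ of finite kinetic energy. Its particle number may be unbounded, but $H\ge E$ holds in every sector. Since $\mathcal C_{\Gamma'}(\zeta^2,\zeta^2)\le0$, the inequality $e(\tilde\Gamma)\ge0$ gives
$$\mathcal E(\gamma)-\mathcal E(\tilde\gamma)\le e(\Gamma)-\mathcal C_\Gamma(\zeta^2,1-\zeta^2/2).\tag{3.2}$$

**Observations.** Work at scale $L$. Fix a real even $b\in C_c^\infty(-1,1)$ with $\int b^2=1$. To *observe* $G=\int g\,d\hat\rho$ with tolerance $\sigma$, put $b_y=\sigma^{-1/2}b((y-G)/\sigma)$. Draw $y$ with density $\operatorname{tr}b_y\Gamma b_y$, and let $\Gamma_y$ be $b_y\Gamma b_y$, normalized.

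Finitely many observations form a *decomposition* of $\Gamma$. A decomposition preserves the position distribution on average. Its *cost* is $\mathbb Ee(\Gamma_y)-e(\Gamma)$. By IMS, each observation costs $CL^8\sigma^{-2}\int|\nabla g|^2\rho$.

In $\Gamma_y$ the variable $G$ is confined to an interval of length $2\sigma$. Suppose $G$ is confined in this way in a state $\Gamma$, and observe it again. For any function $F$ of the positions and any constant $F_*$,
$$\operatorname{Cov}_\Gamma(G,F)=\mathbb E\big[(y-\langle G\rangle_\Gamma)(\langle F\rangle_{\Gamma_y}-F_*)\big],\qquad|y-\langle G\rangle_\Gamma|\le3\sigma.\tag{3.3}$$
This holds because $y-G$ is independent centred noise. Thus conditional means of $F$ control the covariance, and no bound on the variance of $F$ is needed.

**Proposition 4.** Work at scale $L$. Fix bounded open sets $\mathcal O'\Subset\mathcal O$, a constant $A$, and smooth $0\le w,f\le1$ with $w$ and $\nabla f$ supported in $\mathcal O'$. Let $a\ge L$ be small, let $0<\tau\le1$, and put $\kappa=L^8a^{-8}\tau^{-2}$. Assume $\mathfrak m(\mathcal O)\le A$ and $\|\phi_*\|_{L^2(\mathcal O)}\le A$. Assume also that
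$$\mathbb E\|\phi_{\Gamma_y}-\phi_*\|_{L^2(\mathcal O)}\le\delta\le A$$
for every decomposition of $\Gamma$ of cost at most $2\kappa$, including the trivial one.

Then there are a decomposition of cost at most $\kappa$ and numbers $\xi_y\ge0$ with
$$\mathbb E\xi_y\le C\big(e(\Gamma)+\kappa+\tau\delta+L^2\big)$$
and the following property. If $\xi_y+\|\phi_{\Gamma_y}\|_{L^2(\mathcal O)}\le A'$, then, with $\xi=\xi_y+C_{A'}a^{7/5}$, the state $\Gamma_y$ satisfies:

(i) $\|\rho\|_{L^{5/3}(\mathcal O')}\le C_{A'}$ and $\mathcal C(w,f)\ge-\xi$.

(ii) Let $\zeta\in C_c^\infty(\mathcal O')$ with $\sqrt{1-\zeta^2}$ smooth. Let $0\le\gamma''\le1$, with $\zeta\gamma''\zeta$ of finite trace and kinetic energy. Then
$$T(\zeta\gamma\zeta)-T(\zeta\gamma''\zeta)-\int\zeta^2\phi_{\Gamma_y}(\rho-\rho'')\le D\big(\zeta^2(\rho-\rho'')\big)+\xi+C_{A',\zeta}L^2.\tag{3.4}$$

The constants may depend on the fixed data. The result also holds if a negative charge density is added to $\mathfrak m$.

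*Proof.* Since $\Delta\phi_\Gamma\ge4\pi(\rho-\mathfrak m)$, the local mass of $\rho$ and the local $L^{5/2}$ norm of $\phi_\Gamma$ are at most $C(1+\|\phi_\Gamma\|_{L^2(\mathcal O)})$ in every state.

Choose smooth pairs $\chi_i^2+\zeta_i^2=1$, $i=0,1$, with $\zeta_0=1$ near $\overline{\mathcal O'}$, $\zeta_1=1$ near $\operatorname{supp}\zeta_0$, and $\operatorname{supp}\zeta_1\subset\mathcal O$. We treat $(w,f)$ and the two pairs $(\zeta_i^2,1-\zeta_i^2/2)$ simultaneously, writing $(w,f)$ for any of them.

Put $G=\varphi_a*(w\hat\rho)$ and $F=1_{\mathcal O}\,v*(f\hat\rho)$. Since $v\ge v_a$, every state satisfies
$$\mathcal C(w,f)\ge\int\operatorname{Cov}(G(z),F(z))\,dz-\frac{CL^3}a\int w\rho-\int w\rho\;(v-v_a)*\rho.\tag{3.5}$$

Expand $G$ and $F$ in a real Fourier basis $e_k$ of a cube containing $\mathcal O$. The coefficients of $G$ are $G_k=\int g_k\,d\hat\rho$, where $g_k=w\,(\varphi_a*e_k)$ and $|\nabla g_k|\le Ca^{-1}(1+a|k|)^{-4}$. Observe $G_k$ for $|k|\le k_*$, with tolerance
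$$\sigma_k=C_1\tau a^{3/2}(1+a|k|)^{-2}.$$
For $C_1$ large the cost is at most $\kappa$, and $\sum\sigma_k^2\le C\tau^2$. Both bounds are independent of $k_*$. The particle number is bounded, so we can choose $k_*$ such that the remaining modes contribute at most $L^2$ to the covariance in (3.5), for every $y$.

Repeat the observations, with outcome $y'$. By (3.3), Cauchy–Schwarz and (2.5),
$$\mathbb E\Big|\sum_{|k|\le k_*}\operatorname{Cov}_{\Gamma_y}(G_k,F_k)\Big|\le C\tau\,\mathbb E\|\langle F\rangle_{\Gamma_{yy'}}-\langle F\rangle_\Gamma\|_2\le C\tau\,\mathbb E\|\phi_{\Gamma_{yy'}}-\phi_\Gamma\|_{L^2(\mathcal O)}\le C\tau\delta.$$
Let $\xi_y$ be $e(\Gamma_y)$ plus the absolute values of the first two terms on the right of (3.5), summed over the three pairs. Its mean obeys the stated bound.

Apply (3.2) with $\zeta_1$ and $\gamma'=0$. For $n=\zeta_1^2\rho$ this gives
$$c\int n^{5/3}\le T(\zeta_1\gamma\zeta_1)\le C_{A'}+\int n\big(\phi_{\Gamma_y}+\tfrac12v*n+(v-v_a)*\rho\big)\le C_{A'}(1+\|n\|_{5/3}).$$
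So $\|n\|_{5/3}\le C_{A'}$. Since $\|v-v_a\|_{5/4}\le Ca^{7/5}$, the last integral in (3.5) is at most $C_{A'}a^{7/5}$ for the other two pairs. This proves (i).

For (ii), apply (3.2) with $\zeta_0$ and $\gamma'=\chi\gamma\chi+\zeta\gamma''\zeta$, where $\chi=\sqrt{1-\zeta^2}$. Then use IMS for the partition $(\chi_0,\zeta_0\chi,\zeta)$. ∎

Let $j^*(\mu)=\frac25k_0\mu^{5/2}$ be the Legendre transform of $j$. The Fermi sea $\Pi_\mu=1(-L^2\Delta<\mu)$ has density $k_0\mu^{3/2}$. Discarding the positive part of $-L^2\Delta-\mu$, and a direct computation, give respectively
$$T(\zeta\gamma\zeta)\ge\int\zeta^2\big(\mu\rho-j^*(\mu)\big),\qquad T(\zeta\Pi_\mu\zeta)=\int\zeta^2j(k_0\mu^{3/2})+O(L^2).\tag{3.6}$$

**Lemma 5.** Take a sequence of states $\Gamma_y$ as in Proposition 4, with $A'$ fixed and $L,\xi\to0$. Along a subsequence, $\phi_{\Gamma_y}\to\phi$ in $L^{5/2}(\mathcal O')$, and the densities converge weakly to $k_0\phi_+^{3/2}$.

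*Proof.* By compactness there are limits $\phi$ and $\rho$, and the term $D$ in (3.4) converges. Insert (3.6) into (3.4), pass to the limit, and shrink $\zeta$ to a Lebesgue point. On a ball of radius $t$ the term $D$ is $O(t^5)$, so it drops out. Thus, almost everywhere,
$$\mu\rho-j^*(\mu)-\phi\rho\le j(\rho_0)-\phi\rho_0\qquad\text{for all }\mu,\rho_0\ge0.$$
Maximizing over $\mu$ shows that $\rho$ minimizes $j(\rho)-\phi\rho$. ∎

## 4. Screening in every state

**Theorem 6.** Let $0<\eta\le\frac12$. For every $\mathfrak m\ne0$, every state $\Gamma$, every $x$ and every $q\ge1$,
$$\phi_\Gamma\le(1+\eta)\Phi+C_\eta q^{4/3}+e(\Gamma)/q,\tag{4.1}$$
$$\operatorname{avg}_{B(x,\ell(x)/4)}|\phi_\Gamma-\Phi|\le\eta\,\ell(x)^{-4}+C_\eta(1+e(\Gamma))^{4/7}.\tag{4.2}$$
Inequality (4.1) remains true, with the same $\Phi$, if a bounded, compactly supported negative charge density is added to $\mathfrak m$ in $H$ and $\phi_\Gamma$.

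Optimizing over $q$ replaces the last two terms of (4.1) by $C_\eta(1+e(\Gamma))^{4/7}$.

*Proof of (4.1).* For a fixed system let
$$K=\sup_{x,q,\Gamma}q^{-4/3}\big[\phi_\Gamma(x)-(1+\eta)\Phi(x)-e(\Gamma)/q\big].$$
The bracket is at most $\|v*\rho^{TF}\|_\infty$. So $K$ is finite, and if $K>0$, maximizing sequences have bounded $q$.

Suppose $K\to\infty$ along a sequence of systems. Put $k=Kq^{4/3}$ and
$$g_\Gamma=(1+\eta)\Phi+k+e(\Gamma)/q-\phi_\Gamma.$$
For every state, $g_\Gamma\ge0$ and $\Delta g_\Gamma\le8\pi\rho^{TF}$. Choose $q$, $\Gamma$ and the origin so that $g_\Gamma(0)\le1$. Comparison with $2q$ gives $e(\Gamma)/q\le Ck$, and hence $e(\Gamma)=o(k^{7/4})$.

Work at scale $L=\min(\ell(0),k^{-1/4})\to0$. By (2.7), $\Phi+k$ is bounded in $L^{5/2}(B_{1/2})$ and is at least $c$ there. Take $a=\tau=L^{1/10}$, so that the cost $\kappa$ equals $1$ in the original units. Every decomposition of cost at most $2\kappa$ has $\mathbb Eg_{\Gamma_y}(0)=o(1)$ and $\mathbb Ee(\Gamma_y)/q\le C$. By (2.3), it also has $\mathbb E\|\phi_{\Gamma_y}\|_{L^2(B_{1/3})}\le C$. So Proposition 4 applies, with $\phi_*=0$.

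By Markov's inequality we can choose $y$ with $\xi_y\to0$ and $g_{\Gamma_y}(0)\to0$, and with $e(\Gamma_y)/q$ and $\|\phi_{\Gamma_y}\|_{L^2(B_{1/3})}$ bounded. Pass to limits $g$, $\Phi$ and $k'$ of $g_{\Gamma_y}$, $\Phi$ and $k+e(\Gamma_y)/q$. Lemma 5 gives, on $B_{1/4}$,
$$\Delta g\le4\pi k_0\big[(1+\eta)\Phi^{3/2}-((1+\eta)\Phi+k'-g)_+^{3/2}\big]\le-c_\eta+C(\Phi+k')^{1/2}g.$$
By (2.4), $g$ is bounded below by a positive constant near $0$. But (2.2) gives $\operatorname{avg}_{B_t}g\le Ct^{1/5}$ for all small $t$, a contradiction. ∎

*Proof of (4.2).* Let $\bar f(x)$ be the average of $f$ over $B(x,\varepsilon\ell(x))$. The number $\varepsilon=\varepsilon(\eta)\le1/100$ is chosen at the end. It suffices to bound
$$K=\sup_{x,q,\Gamma}q^{-4/3}\big[(1-\eta)\bar\Phi(x)-\bar\phi_\Gamma(x)-e(\Gamma)/q\big].$$
Indeed, together with (4.1) this gives $\overline{|\phi_\Gamma-\Phi|}\le3\eta\bar\Phi+C_\eta(1+e)^{4/7}$. A covering argument and (2.7) then give (4.2), after renaming $\eta$.

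*A positive supremum is attained.* Let $\nu$ be the uniform probability measure on $B(x,t)$, where $t=\varepsilon\ell(x)$, and let $p=1/\max(|\cdot-x|,t)$. Then $v*\nu\le\frac32p$ and $v(y-z)\ge\frac t2p(y)p(z)$. The mean electron repulsion is at most $2e+C_{\mathfrak m}$, because the Hamiltonian with half the repulsion is bounded below. Hence
$$I(\rho,\nu)\le C/t+C\sqrt{(e+C_{\mathfrak m})/t},$$
and the bracket is at most $C_{\mathfrak m}(t^{-1/2}+q/t)$. This confines $(x,q)$ to a compact set. For fixed $(x,q)$, the optimal state is a ground state of $\mathfrak m+q\nu$, and the optimal value is continuous in $(x,q)$.

Suppose $K\to\infty$, with the maximum attained at $(0,q,\Psi)$. Put $k=Kq^{4/3}$, $L=\ell(0)$ and
$$g_\Gamma=\phi_\Gamma-(1-\eta)\Phi+k+e(\Gamma)/q.$$
Then $\bar g_\Gamma\ge0$ everywhere, for every state. Moreover, $e'(\Gamma)=q\bar g_\Gamma(0)$ is the excess energy for $\mathfrak m+q\nu$. As before, $e(\Psi)/q\le Ck$ and $e(\Psi)=o(k^{7/4})$.

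We shall construct, at scale $L$, limits $g,\Phi,\rho$ on $B_{1/8}$. They satisfy $\bar g\ge0$ on $B_{1/10}$ and $\bar g(0)=0$, where the averages use the uniform limit of $\ell$. They also satisfy
$$\Delta g\le4\pi\big(\rho-(1-\eta)k_0\Phi^{3/2}\big),\qquad\rho\le k_0\min\big(2\Phi,(1-\eta)\Phi+g_+\big)^{3/2}.\tag{4.3}$$

*Case 1: $kL^4$ is bounded.* Then $L\to0$. Apply (2.3) to the function $2\Phi+C(1+e(\Gamma_y))^{4/7}-\phi_{\Gamma_y}$, which is nonnegative by (4.1). Its expected average over $B_{\varepsilon L}$ is $O(L^{-4})$, because $\bar g_\Psi(0)=0$. This verifies the hypothesis of Proposition 4 for $\Psi$, with $a=\tau=L^{1/10}$. Select $y$ as before, now with $\xi_y$, $e(\Gamma_y)$ and $\bar g_{\Gamma_y}(0)$ tending to zero at scale $L$. Lemma 5 and (4.1) give (4.3).

*Case 2: $kL^4\to\infty$.* Use the original units, and let $B=B_{L/4}$. For any state and $0<c_1\le1$, (4.1) gives
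$$h:=2\Phi+C(q/c_1)^{4/3}+c_1e(\Gamma)/q-\phi_\Gamma\ge0.$$
By (2.3), for a suitable $c_1=c_1(\varepsilon)$,
$$h\ge c_1\big(\bar h(0)+\rho_\Gamma(B)/L\big)-CL^{-4}\quad\text{on }B.$$
Also $\bar h(0)\ge-\bar\phi_\Gamma(0)\ge k+(e-e')/q-CL^{-4}$. Since $q^{4/3}+L^{-4}+q/L=o(k)$, we obtain
$$e'(\Gamma)-\phi_\Gamma-q\,v*\nu\ge\tfrac12c_1k+c_1(1+\rho_\Gamma(B))/L-2\Phi\quad\text{on }B.$$

Let $\zeta$ be a cutoff supported in $B$ and equal to $1$ on $B_{L/6}$. Insert the last inequality into (2.1) for the system $\mathfrak m+q\nu$, with $\zeta^2$ in place of $\zeta$. For $n=\int\zeta^2\rho_\Psi$, Cauchy–Schwarz gives $n^2\le\int\zeta^4\rho_\Psi\,(1+\rho_{\Gamma_x}(B))$. Using Lieb–Thirring and (2.7),
$$\tfrac12c_1k\int\zeta^4\rho_\Psi\le CL^{-7}+CnL^{-2}-c_1n^2/L\le C_\varepsilon(L^{-7}+L^{-3}).$$
Thus $\rho_\Psi\to0$ in $L^1(B_{1/6})$ at scale $L$. On that ball, $g_\Psi$ is the potential of a bounded measure plus a harmonic function. Since $\bar g_\Psi\ge0=\bar g_\Psi(0)$, Harnack's inequality bounds the harmonic function on $B_{1/8}$. We obtain (4.3) with $\rho=0$.

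*Conclusion.* By (4.3), $\Delta g\le C\Phi^{3/2}$. So (2.2) gives $\tilde g:=g+C\varepsilon^{1/5}\ge0$ on $B_{1/10}$, with a universal $C$. By (4.3) and (2.7),
$$-\Delta\tilde g+C\Phi^{1/2}\tilde g\ge c\eta.$$
Then (2.4) gives $0=\bar g(0)\ge c\eta-C\varepsilon^{1/5}$. This is false for small $\varepsilon(\eta)$. ∎

**Corollary 7.** (a) For every ground state $\Psi$ and every $x$,
$$|v*(\rho_\Psi-\rho^{TF})(x)|\le\eta\,\ell(x)^{-4}+C_\eta(1+\ell(x)).\tag{4.4}$$

(b) If $r\le1$ and $\mathfrak m$ vanishes on $B(x,4r)$, then every state satisfies
$$\big(\operatorname{avg}_{B(x,r)}\phi_\Gamma^2\big)^{1/2}+r^{-1}\rho_\Gamma(B(x,r))\le C\big(r^{-4}+\sqrt{e(\Gamma)/r}\big).\tag{4.5}$$
This includes the case $\mathfrak m=0$.

(c) Suppose $\mathfrak m=Z\delta_0$ on $B_{100r}$, $r\to0$, $Zr^3\to\infty$ and $e(\Gamma)=o(r^{-7})$. Then $[\phi_\Gamma-\Phi]_r=o(r^{-4})$.

*Proof.* (a) Let $\ell=\ell(x)$ and $u=\phi_\Psi-\Phi$. Testing $\Delta u$ against a cutoff and using (4.2) gives $\rho_\Psi(B(x,\ell/6))\le C(\ell^{-3}+\ell)$. Next, (2.1), (4.1) with $q=1$, and Lieb–Thirring give
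$$\int_{B(x,\min(\ell,1)/8)}\rho_\Psi^{5/3}\le C(\ell^{-7}+\ell).$$
If $\ell>1$, then $u(x)$ differs from its average over $B(x,\ell/6)$ by at most $C\ell$. If $\ell\le1$, then at scale $\ell$ we have $|u(x)|\le\operatorname{avg}_{B(x,t)}|u|+Ct^{1/5}$, and we choose $t$ small. In both cases (4.2), with a smaller $\eta$, finishes the proof.

(b) Let $\nu$ be the uniform probability measure on $B(y,r)$, where $|y-x|\le2r$. Put
$$F(t)=E(\mathfrak m+t\nu)-E(\mathfrak m)+tI(\mathfrak m,\nu)+t^2D(\nu).$$
Then $F'(t)$ is the $\nu$-average of the ground-state potential of $\mathfrak m+t\nu$. For $t>0$ it is at least $-C(1+t^{-1/3})$, by (a) and (2.7). For $t<0$ it is at most $Cr^{-4}$, by (4.1), or trivially if $\mathfrak m=0$. Hence
$$-C(1+|t|r^{-4})\le F(t)\le e(\Gamma)+t\int\phi_\Gamma\,d\nu+Ct^2/r.$$
Taking $t=\pm\sqrt{(1+e)r}$ bounds $|\int\phi_\Gamma d\nu|$ by the right side of (4.5). Subharmonicity then bounds $\phi_\Gamma$ from above on $B(x,2r)$, and (2.3) gives (4.5).

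(c) At scale $r$, (4.2) gives convergence in $L^1$ near the annulus. Precompactness in $L^{5/2}_{loc}$ upgrades this to $L^2$. ∎

## 5. A finer estimate near an isolated nucleus

Section 6 needs relative precision better than $s^{1/2}$ at distance $s$ from a heavy nucleus. We prove precision $s^{0.51}$.

**Proposition 8.** Suppose $r\le1$ and $\mathfrak m=Z\delta_0$ on $B_{100r}$. For every $s\le r$ and every state,
$$[\phi_\Gamma-S]_s\le C\,\Theta(s,e(\Gamma)),\qquad\Theta(s,e)=s^{-4}(Zs^3)^{-1/4}+s^{-3.49}+r^{-4}+\sqrt{e/s}.$$

*Proof.* The best constant $K$ for a given system and radius $r$ is finite, by (4.5). Suppose $K\to\infty$. Choose $s$ and $\Gamma$ with $[\phi_\Gamma-S]_s\ge\frac12K\Theta(s,e)$.

By (4.5), $\Theta(s,e)=o(s^{-4})$. Hence $s\to0$, $s/r\to0$, $Zs^3\to\infty$ and $e=o(s^{-7})$. Corollary 7(c) and (2.6) then show that $\delta:=Ks^4\Theta(s,e)\to0$. From now on work at scale $L=s$, where $e(\Gamma)+L^{1.02}=o(\delta^2)$.

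*Selection of a state.* Take $a=L^{0.74}$ and $\tau=L^{0.51}$. Then $\kappa=L^{1.06}$ and $a^{7/5}=L^{1.036}$. For a decomposition of cost at most $2\kappa$, put $u_y=(\phi_{\Gamma_y}-S)/\delta$. By the definition of $K$, for $t\le r/s$,
$$[u_y]_t\le C(1+t^{-4.75})\,Y,\qquad Y=1+\Big(\frac{e(\Gamma_y)}{e(\Gamma)+L^{1.02}}\Big)^{1/2},\qquad\mathbb EY^2\le C.$$
So Proposition 4 applies on any fixed annulus, with $\phi_*=S$ and a constant multiple of $\delta$.

We have $\mathbb E[u_y]_1\ge\frac12$ and $\mathbb E[u_y]_1^2\le C$. Thus $[u_y]_1\ge\frac14$ with probability at least $c$. Choose such a $y$ with $Y\le C$ and $\xi_y=o(\delta^2)$. Then $u=u_y$ satisfies, with a universal $C$,
$$[u]_1\ge\tfrac14,\qquad[u]_t\le C(1+t^{-4.75}).\tag{5.1}$$

*An exact Fermi sea for $S$.* The map $(J\psi)(x)=|x|^{-3}\psi(x/|x|^2)$ is a unitary involution. The Kelvin transform preserves the Dirichlet integral, so for $\zeta$ supported away from $0$,
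$$J\zeta(-L^2\Delta-\mu|x|^{-4})\zeta J=\tilde\zeta(-L^2\Delta-\mu)\tilde\zeta,\qquad\tilde\zeta(x)=|x|^2\zeta(x/|x|^2).$$
The projection $J\Pi_\mu J$ has density $k_0\mu^{3/2}|x|^{-6}$. Therefore (3.6) also holds with $\mu$ replaced by the function $\mu|x|^{-4}$ and $\Pi_\mu$ replaced by $J\Pi_\mu J$.

*Linearization.* Put $\rho_S=k_0S^{3/2}$ and $n=\Delta u/4\pi=(\rho-\rho_S)/\delta$. Use (3.4) with the cutoff $\sqrt\lambda\,\zeta$, for small fixed $\lambda$. For real $t,t'$, use the lower bound in (3.6) with potential $(1+\delta t)S$. Take for $\gamma''$ the Fermi sea of $(1+\delta t')S$. Expanding and dividing by $\lambda\delta^2$ gives
$$\int\zeta^2\Big[(tS-u)n-\tfrac34S\rho_S(t^2+t'^2)+\tfrac32t'\rho_Su\Big]\le2\lambda D(\zeta^2n)+C_{\zeta,t'}\lambda+o(1).\tag{5.2}$$
Here
$$-4\pi\int\zeta^2un=\|\nabla(\zeta u)\|_2^2-\|u\nabla\zeta\|_2^2,\qquad D(\zeta^2n)\le C_\zeta\big(1+\|\nabla(\zeta u)\|_2^2\big).$$
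With $t=t'=0$ and $\lambda$ small, (5.2) bounds $u$ in $H^1_{loc}$. Pass to a weak limit, which satisfies (5.1) within the annulus, and then let $\lambda\to0$. By lower semicontinuity, the left side of (5.2) is nonpositive for the limit.

This remains true when $t,t'$ are replaced by smooth functions $p,p'$. To see this, replace $\zeta$ by $\zeta\,\sigma^{-1}b((t-p)/\sigma)\,b((t'-p')/\sigma)$, integrate over $t,t'$, and let $\sigma\to0$. By density it is true for $p,p'\in H^1_{loc}$.

Take $p'=u/S$ and $p=(u+\varepsilon f)/S$, with $f$ smooth. The integrand becomes $\varepsilon\zeta^2f\,(n-\frac32\rho_Su/S)+O(\varepsilon^2)$. Since $\varepsilon$ may have either sign,
$$\Delta u=18|x|^{-2}u.$$
Exhausting $\mathbb R^3\setminus\{0\}$ by annuli, we obtain a global solution satisfying (5.1). Its component of angular momentum $l$ is a combination of the powers $|x|^\alpha$ with $\alpha(\alpha+1)=18+l(l+1)$. These exponents satisfy $\alpha>3$ or $\alpha\le-(1+\sqrt{73})/2<-4.77$. The growth bound in (5.1) forces $u=0$, which contradicts $[u]_1\ge\frac14$. ∎

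## 6. Decoupling a core from its surroundings

Put $\beta=0.2495$, so that $1.49/5.98<\beta<\frac14$. Write $\mathsf H=H-E(\mathfrak m)$.

**Lemma 9.** Let $r$ be small, and let $\mathfrak m$ consist of point nuclei at mutual distances at least $100r$. Let $\omega\ge r^{-7}$ and $s=\omega^{-1/5.98}$. Assume one of the following.

(a) $g$ is Lipschitz, supported in $B_{3\omega r}$, harmonic in each $B(R_l,2s)$, and $|\nabla g|\le r^2(r+|x|)^{-3}$.

(b) There is no nucleus in $B_{100r}$, and $g=r\,v*\nu$, where $\int\nu=0$ and $|\nu|\le r^{-3}1_{B_r}$.

Then $G=\sum_ig(x_i)$ satisfies, in every particle sector,
$$\big\|1(\omega/4\le\mathsf H\le\omega)\;G\;1(\mathsf H\le\omega/16)\big\|\le Cr^{-1}\omega^\beta.$$

*Proof.* Let $\psi',\psi$ be unit vectors in the two spectral subspaces. The states $(\psi\pm\psi')/\sqrt2$ have $e\le\omega$. In terms of their potentials $\phi_\pm$,
$$\operatorname{Re}\langle\psi',G\psi\rangle=\frac1{8\pi}\int(\phi_+-\phi_-)\Delta g.\tag{6.1}$$

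(a) Call a nucleus *heavy* if $Z_l\ge s^{-6}$. Write
$$g=g_0+\sum_{l\text{ heavy}}\theta_s(x-R_l)\,(g-g(R_l)).$$
Around a heavy nucleus, Proposition 8 gives $[\phi_+-\phi_-]_s\le Cs^{-3.49}$. The Laplacian of the $l$-th summand is supported in that annulus and is bounded by $Cs^{-1}r^2(r+|R_l|)^{-3}$. By (6.1) and the separation of the nuclei, the sum contributes at most
$$Cr^{-1}s^{-1.49}\log\omega\le Cr^{-1}\omega^\beta.$$

The function $g_0$ obeys the same gradient bound up to a constant, and is constant on the heavy cores $B(R_l,s)$. If $e\le\omega$, each ball of radius $r$ contains on average at most $Cs^{-6}$ electrons outside those cores. This follows from (4.5), summed over dyadic annuli around a heavy nucleus, and from (4.5) and Gauss's law around any other nucleus. Hence $\int|\nabla g_0|^2\rho\le Q:=Cr^{-2}s^{-6}$.

We now use the argument behind the $f$-sum rule. Put $G_0=\sum g_0(x_i)$. For a unit vector $\psi$ in the range of $1(\mathsf H\le\omega)$ and all real $t$,
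$$0\le e(e^{itG_0}\psi)\le\omega+t\langle i[\mathsf H,G_0]\rangle_\psi+t^2Q.$$
So the commutator, compressed to this range, has norm at most $2\sqrt{\omega Q}$. The off-diagonal block of $G_0$ equals $\int_0^\infty e^{-t\mathsf H}Ye^{t\mathsf H}dt$, where $Y$ is the corresponding block of the commutator. Its norm is therefore at most $C\sqrt{Q/\omega}=Cr^{-1}s^{-0.01}$.

(b) Write $(1-\theta_{\omega r})g=v*\nu_1$. Then $|\nu_1|\le Cr^2(\omega r)^{-4}1_{B_{2\omega r}}$. Sweep the part of $\nu_1$ in each $B(R_l,r)$ onto the concentric sphere of radius $t$ by the Poisson kernel, and average over $2r\le t\le3r$.

The resulting density $\nu_2$ has the same size and vanishes within distance $r$ of the nuclei. Its potential equals $v*\nu_1$ outside the balls $B(R_l,3r)$. Thus $g-v*\nu_2$ satisfies (a) up to a constant. By (6.1) and (4.5), $v*\nu_2$ contributes at most $Cr\omega^{-1}\sqrt{\omega/r}\le C$. ∎

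The next lemma is where $\beta<\frac14$ is needed.

**Lemma 10.** For $i=1,2$ let $\mathsf H_i\ge0$, with spectral projections $P_0=1(\mathsf H_i<4)$ and $P_m=1(4^m\le\mathsf H_i<4^{m+1})$ for $m\ge1$. Let $X_i$ be bounded and self-adjoint, with
$$\|P_mX_iP_{m'}\|\le\begin{cases}2^{\max(m,m')},&|m-m'|\le1,\\4^{\beta\max(m,m')},&|m-m'|\ge2.\end{cases}$$
Then $|\langle X_1\otimes X_2\rangle|\le C\Omega$ in every joint state, where $\Omega=\langle1+\mathsf H_1+\mathsf H_2\rangle$.

*Proof.* It suffices to treat a unit vector $\psi$. Put $\psi_{mn}=\|P_m\otimes P_n\psi\|$, so that $\sum4^{\max(m,n)}\psi_{mn}^2\le\Omega$. Expand the expectation in blocks. Call a pair of indices *near* if they differ by at most one, and *far* otherwise.

Terms with both pairs near contribute at most $C\Omega$, by Cauchy–Schwarz.

If $(m,m')$ is near and $n\ge n'+2$, then $\sum_{m,m'}2^m\psi_{mn}\psi_{m'n'}\le C2^{-n}\Omega$. These terms, and the symmetric ones, contribute at most $C\Omega\sum_nn\,4^{\beta n}2^{-n}$.

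If both pairs are far and $n$ is the largest of the four indices, one factor $\psi$ is at most $2^{-n}\sqrt\Omega$ and the other is at most $1$. These terms contribute at most $C\sqrt\Omega\sum_nn^34^{2\beta n}2^{-n}$. Both series converge. ∎

### Exchanging cores

Let $\mathfrak m$ vanish on $B_{100r}$. The energy of inserting an atom at the origin is
$$W(Z)=E(\mathfrak m+Z\delta_0)+Z\,v*\mathfrak m(0)-E(\mathfrak m)-E(Z\delta_0).$$
Define $W^{TF}$ in the same way. Write $\mathcal C_r(\Gamma)=\mathcal C_\Gamma(\theta_r,1-\theta_r)$.

If $u=v*\mu$ and $\mu$ is an $L^{5/3}$ function near $B_{2r}\setminus B_r$, then
$$I(\theta_r\mu,(1-\theta_r)\mu)\ge-Cr[u]_r^2.\tag{6.2}$$
Indeed, apply (2.5) to both factors and integrate by parts. The left side becomes $\frac1{4\pi}\int\theta_r(1-\theta_r)|\nabla u|^2+O(r[u]_r^2)$.

Let $\Gamma_1$ be a state of $\mathfrak m+Z_1\delta_0$ and $\Gamma_2$ a state of $Z_2\delta_0$, both with $e\le r^{-7}$, where $r\le1$. Glue the inside of each to the outside of the other, using (3.1) with $\sqrt{\theta_r}$ and $\sqrt{1-\theta_r}$. This gives trial states for $\mathfrak m+Z_2\delta_0$ and $Z_1\delta_0$.

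The total mean-field electrostatic energy changes by $-I(\theta_r\mu,(1-\theta_r)\mu)$, where $v*\mu=\phi_{\Gamma_1}-\phi_{\Gamma_2}$. The IMS errors are $O(r^{-5})$ by (4.5). Hence
$$W(Z_2)-W(Z_1)\le Cr[\phi_{\Gamma_1}-\phi_{\Gamma_2}]_r^2+\sum_{i=1,2}\big(e(\Gamma_i)-\mathcal C_r(\Gamma_i)\big)+Cr^{-5}.\tag{6.3}$$
The same exchange of TF densities, with the convexity of $j$, gives
$$W^{TF}(Z_2)-W^{TF}(Z_1)\le Cr[\Phi_{\mathfrak m+Z_1\delta_0}-\Phi_{Z_2\delta_0}]_r^2.\tag{6.4}$$

**Proposition 11.** Consider any sequence of molecules $\mathfrak m+Z\delta_0$ whose nuclei have mutual distances at least $100r$, with $r\to0$ and $Zr^3\to\infty$. There are states with $e(\Gamma)=o(r^{-7})$ and $\mathcal C_r(\Gamma)\ge-o(r^{-7})$.

*Proof.* Work at scale $r$ and fix $0<\varepsilon\le1/20$. We construct states with $e=o(1)$ and $\mathcal C:=\mathcal C(\theta,1-\theta)\ge-C\varepsilon^{3/2}-o(1)$. A diagonal argument then finishes the proof.

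*Step 1: the shell and the monopole.* Start from a ground state. Observe $G_0=\int\theta_\varepsilon d\hat\rho$ with tolerance $r^{1/10}$. By (4.5) the cost is $o(1)$, so we can select an outcome with $e=o(1)$.

Apply Proposition 4 to this state, on the annulus $\varepsilon/2<|x|<4$, with $a=\tau=r^{1/10}$ and $(w,f)=(\theta-\theta_\varepsilon,1-\theta)$. Its hypothesis follows from (4.5). We obtain a state $\Gamma$, in which $G_0$ is still confined, with
$$e(\Gamma)=o(1),\qquad\mathcal C(\theta-\theta_\varepsilon,1-\theta)\ge-o(1).$$
The function $(1-\theta)v$ is the potential of a smooth charge supported in $\bar B_2\setminus B_1$. So (3.3) and (4.5) give
$$\operatorname{Cov}_\Gamma\Big(G_0,\int(1-\theta)v\,d\hat\rho\Big)=o(1).$$

*Step 2: the other multipoles.* The isometry $f\mapsto\sqrt\theta f\oplus\sqrt{1-\theta}f$ turns $\Gamma$ into a joint state on two Fock spaces. Give the first the Hamiltonian $\mathsf H_1$ of the atom $Z\delta_0$, and the second the Hamiltonian $\mathsf H_2$ of $\mathfrak m$. Each is measured from its own minimum.

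Let $1+p_z$ be the Poisson kernel of $B_{1/4}$ for normalized surface measure, and put $f_z=v_{1/4}(\cdot-z)-v_{1/4}$. For $|x|\le2\varepsilon$ and $|y|\ge1$,
$$v(x-y)=v(y)+\operatorname{avg}_{|z|=1/4}\,p_z(x)f_z(y).$$
By Step 1,
$$\mathcal C(\theta_\varepsilon,1-\theta)=o(1)+\operatorname{avg}_z\operatorname{Cov}(X_1,X_2),$$
where $X_1=\int\theta_\varepsilon p_z\,d\hat\rho_1$ and $X_2=\int f_z\,d(\hat\rho_2-\mathfrak m)$.

The function $p_z$ is harmonic and vanishes at $0$, so its spherical means vanish. In any atomic state, Proposition 8 therefore gives
$$|\langle X_1\rangle|=\frac1{4\pi}\Big|\int(\phi-S)\Delta(\theta_\varepsilon p_z)\Big|\le C\varepsilon^2[\phi-S]_\varepsilon\le\big(C\varepsilon^{3/2}+o(1)\big)\langle1+\mathsf H_1\rangle^{1/2}.$$
In any state of $\mathfrak m$, (4.5) gives $|\langle X_2\rangle|\le C\langle1+\mathsf H_2\rangle^{1/2}$. These two inequalities bound the near blocks in Lemma 10.

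For the far blocks, apply Lemma 9(a) to $X_1$ and Lemma 9(b) to $X_2$, with $\omega=4^{m+1}r^{-7}$ in the original units. Here $s\le r^{1.17}\ll\varepsilon r$, as the harmonicity assumption requires. At scale $r$, for $m\ge m'+2$,
$$\|P_mX_iP_{m'}\|\le Cr^{2-7\beta}4^{\beta m}=o(1)\,4^{\beta m}.$$
Lemma 10, applied on the finitely many sectors that occur, now yields
$$\mathcal C\ge-o(1)-\big(C\varepsilon^{3/2}+o(1)\big)\langle1+\mathsf H_1+\mathsf H_2\rangle.\tag{6.5}$$

*Step 3: closing the estimate.* Let $\mu=\mathfrak m+Z\delta_0-\rho_\Gamma$. By IMS, (6.2) and (4.5),
$$\langle\mathsf H_1+\mathsf H_2\rangle=W(Z)+e(\Gamma)-I(\theta\mu,(1-\theta)\mu)-\mathcal C+o(1)\le W(Z)+C-\mathcal C.$$
If $W(Z)\le C$ at scale $r$, then (6.5) gives the desired bound for small $\varepsilon$.

For $\mathfrak m=0$ we have $W=0$, so the proposition is proved for atoms. For general $\mathfrak m$, use (6.3) with $Z_1=0$ and $Z_2=Z$. Take $\Gamma_2$ from the atomic case. Take $\Gamma_1$ from Proposition 4, applied to a ground state of $\mathfrak m$ on the nucleus-free ball $B_4$, with $(w,f)=(\theta,1-\theta)$ and $a=\tau=r^{1/10}$. Together with (4.5), this gives $W(Z)\le C$. ∎

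## 7. Proof of Theorem 1

By the Feynman–Hellmann formula,
$$W^{TF}(Z)=\int_0^Z(\Phi_{\mathfrak m+z\delta_0}-\Phi_{z\delta_0})(0)\,dz.$$
The integrand is nonnegative and increases with $\mathfrak m$. If $\mathfrak m(\bar B_t)\ge\mu$ and $\mu\le t^{-3}$, then
$$W^{TF}(Z)\ge c\min(Z,t^{-3})\,\mu/t.\tag{7.1}$$
To see this, decrease $\mathfrak m$ to a measure of mass $\mu$ in $\bar B_t$, take $z\le t^{-3}$, and work at scale $t$. The difference $g$ of the two potentials solves $(-\Delta+V)g=4\pi\mathfrak m$ with $0\le V\le C\Phi_{\mathfrak m+z\delta_0}^{1/2}$. Now apply (2.4).

**Proposition 12.** In the molecule $\mathfrak m+Z\delta_0$, let the nucleus at $0$ belong to a closest pair, and let its partner have charge at least $Z$. Then
$$|W(Z)-W^{TF}(Z)|\le\eta\,W^{TF}(Z)+C_\eta.$$

*Proof.* Let $d$ be the distance within the pair. For $\varepsilon\le1/100$ and $\Lambda\ge1$, put
$$d_*=\min(d,1/\Lambda),\qquad r=\varepsilon d_*,\qquad z=\min(Z,\Lambda d_*^{-3}).$$

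*From $Z$ to $z$.* Suppose $z<Z$. As $\Lambda\to\infty$ with $\varepsilon$ fixed, we have $r\to0$ and $zr^3\to\infty$. For $\{Z_1,Z_2\}=\{z,Z\}$, the Sommerfeld asymptotics and (2.6) give
$$[\Phi_{\mathfrak m+Z_1\delta_0}-\Phi_{Z_2\delta_0}]_r\le Cd^{-4}+o(r^{-4}).$$
Insert the states of Proposition 11 into (6.3), and use Corollary 7(c) and (6.4). This gives
$$|W(Z)-W(z)|+|W^{TF}(Z)-W^{TF}(z)|\le(C\varepsilon+o(1))\,d_*^{-7}.$$
The $o(1)$ is uniform over molecules, since those statements hold for arbitrary sequences. Both nuclei of the pair have charge at least $d^{-3}$, so (7.1) gives $d_*^{-7}\le CW^{TF}(Z)+\Lambda^7$. Fix $\varepsilon$, and then $\Lambda$, so that the error is at most $\frac\eta2W^{TF}(Z)+C_\eta$.

*From $z$ to $0$.* Let $\ell_0$ be the value of $\ell(0)$ for $\mathfrak m$. For $\mathfrak m+t\delta_0$ we have $\frac12\min(\ell_0,t^{-1/3})\le\ell(0)\le t^{-1/3}$. Integrate (4.4) at $x=0$ over $0<t<z$, both for the molecule and for the atom. By Feynman–Hellmann, for every $\eta'>0$,
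$$|W(z)-W^{TF}(z)|\le\eta'\big(z\ell_0^{-4}+z^{7/3}\big)+C_{\eta'}.$$
The partner nucleus gives $\ell_0\le\max(d,Z^{-1/3})$, and hence $z\le\Lambda\max(\ell_0^{-3},\Lambda^3)$.

If $\ell_0\ge1/\Lambda$, the parenthesis is at most $C_\Lambda$. Otherwise it is at most $C_\Lambda\min(Z,\ell_0^{-3})\ell_0^{-4}$, which is at most $C_\Lambda W^{TF}(Z)$ by (7.1). Choosing $\eta'$ small finishes the proof. ∎

*Proof of Theorem 1.* Remove the nuclei one at a time, always taking a lighter member of a closest pair. The insertion energies $W$ add up to $\mathcal D$, and the energies $W^{TF}\ge0$ add up to $\mathcal D^{TF}$. Sum the estimate of Proposition 12 over the $M-1$ steps. ∎

## 8. Proofs of Theorems 3 and 2

*Proof of Theorem 3.* We may assume $R\ge1$ and $\operatorname{supp}\mathfrak m\subset B_R$. Since $E_N$ is nonincreasing and $E$ is attained, it suffices to treat a ground state $\Psi$.

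By (4.2), the average of $|\phi_\Psi|$ over $B_{50R}\setminus B_{2R}$ is bounded. Testing $\Delta\phi_\Psi$ against $\theta_{6R}$ and $\theta_{24R}$ gives
$$\rho(B_{24R})\le Z+CR,\qquad\rho(B_{24R}\setminus B_{12R})\le CR.$$

By (4.1), every state has $\phi_\Gamma\le C+e(\Gamma)$ on $\partial B_{2R}$. The Dirichlet Green function of the exterior of this ball, normalized to have the singularity $v$, is at least $1/(2|x|+2|y|)$ for $|x|\ge12R$ and $|y|\ge24R$. So, for $|x|\ge12R$,
$$e(\Gamma)-\phi_\Gamma(x)\ge-\frac{CR}{|x|}+\int_{|y|>24R}\frac{\rho_\Gamma(y)}{2(|x|+|y|)}\,dy.$$
Insert this into (2.1) with $\zeta^2=(1-\theta_{12R})\min(|x|,t)$, let $t\to\infty$, and symmetrize in $x,y$. The number $n$ of electrons outside $B_{24R}$ then satisfies
$$\tfrac14\langle n(n-1)\rangle\le CR\,(\langle n\rangle+CR).$$
Hence $\langle n\rangle\le CR$, and $N\le Z+CR$. ∎

**Lemma 13.** If $\mathfrak m$ has integer total charge $Z\ge1$ and lies in a unit ball, then $0\le E_Z(\mathfrak m)-E(\mathfrak m)\le C$.

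*Proof.* Put $e_N=E_N-E$. By Theorem 3, $e_N=0$ for some $N\le Z+C$. So it suffices to show that $e_N\le A$ implies $e_{N-1}\le C(A)$. We may assume $e_{N-1}>e_N$. Then $E_N$ has an eigenfunction, with density $\rho$.

Fix a small $L=L(A)$. If $Z\le CL^{-6}$, then $e_{N-1}\le|E|\le C(A)$. Otherwise some ball of radius $L$ carries charge at least $L^{-3}$, so by continuity $\ell(x)=L$ for some $x$.

Let $\zeta$ be a cutoff supported in $B(x,L/6)$ and equal to $1$ on $B(x,L/8)$. For $L(A)$ small enough, (4.2) and (2.7) give $\int\zeta^2\rho\ge cL^{-3}$ and $\int|\nabla\zeta|^2\rho\le CL^{-5}$. By (2.1), (4.1) with $q=2$, and Lieb–Thirring,
$$\big(\tfrac12e_{N-1}-A-C\big)\int\zeta^2\rho\le CL^{-7}.$$
This bounds $e_{N-1}$. ∎

*Proof of Theorem 2.* (a) Combine $E_N\ge E$, Theorem 1 with $\eta=\frac12$, and Lemma 13 for each atom.

(b) By (a), $\mathcal D^{TF}\le CM$. In the removal procedure of Section 7, a step with closest distance $d<t\le1$ contributes $W^{TF}\ge c/t$, by (7.1) with $\mu=1$. There are at most $CtM$ such steps, and after them all distances are at least $t$. The choices $t=c/M$ and $t=c$ give the last two claims.

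(c) Let the closest distance be $d\le1$. By Proposition 12 and (7.1),
$$0\ge W\ge\tfrac12W^{TF}-C\ge c/d-C.$$

(d) For $R\le1$, Lemma 13 shows that the neutral Born–Oppenheimer energy equals $\mathcal D+O(1)$, uniformly in the charges. By [BL], $\mathcal D^{TF}\to D_\infty R^{-7}$ as $Z_1=Z_2\to\infty$. The joint limit is the same, because $\mathcal D^{TF}$ increases in each charge. By Theorem 1, the limsup in (d) is at most $\eta D_\infty R^{-7}+C_\eta$ for every $\eta>0$. This is $o(R^{-7})$. ∎

## References

[BL] H. Brezis, E. H. Lieb, *Long range atomic potentials in Thomas–Fermi theory*, Comm. Math. Phys. 65 (1979).

[CFZ] M. Cranston, E. Fabes, Z. Zhao, *Conditional gauge and potential theory for the Schrödinger operator*, Trans. Amer. Math. Soc. 307 (1988).

[G] Y. Goto, *Born–Oppenheimer potential energy surfaces for Kohn–Sham models in the local density approximation*, arXiv:2104.09057.

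[HPS] D. Hundertmark, N. Pattakos, M. R. Schulz, *On the excess charge problem of atoms*, arXiv preprint, April 2025.

[I] V. Ivrii, *Asymptotics of the ground state energy of heavy molecules and related topics*, arXiv:1210.1132.

[Le] M. Lewin, *Geometric methods for nonlinear many-body quantum systems*, J. Funct. Anal. 260 (2011).

[L1] E. H. Lieb, *Thomas–Fermi and related theories of atoms and molecules*, Rev. Mod. Phys. 53 (1981).

[L2] E. H. Lieb, *Bound on the maximum negative ionization of atoms and molecules*, Phys. Rev. A 29 (1984).

[LS] E. H. Lieb, R. Seiringer, *The Stability of Matter in Quantum Mechanics*, Cambridge University Press, 2010.

[N] P. T. Nam, *New bounds on the maximum ionization of atoms*, Comm. Math. Phys. 312 (2012).

[O] OpenAI, *Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms*; *Generalized ionization energies for full Coulomb atoms*; *Generalized outer-electron radii of neutral Coulomb atoms*. Preprints, September 2026, github.com/openai/math.

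[Sa] A. Samojlow, PhD thesis, University of Copenhagen (see the account in [G]).

[S1] J. P. Solovej, *Asymptotic neutrality of diatomic molecules*, Comm. Math. Phys. 130 (1990).

[S2] J. P. Solovej, *The ionization conjecture in Hartree–Fock theory*, Ann. of Math. 158 (2003).

[S3] J. P. Solovej, *A new look at Thomas–Fermi theory*, Mol. Phys. 114 (2016), arXiv:1601.00497.
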